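\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Hi}{\mathcal H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bq}{\mathbf q}
\newcommand{\bz}{\mathbf z}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\Large\textsc{The Exact Resonance and the Scattering Matrix\\ in the massless Spin-Boson Model without Cut-offs}}
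\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the resonance of the massless Spin-Boson model exactly, with no weak-coupling assumption. The form factor is the relativistic one, without infrared regularization or ultraviolet cut-off, and the Ohmic coupling constant is any $0<\alpha<1/2$. With $\delta=\pi\alpha/(2-2\alpha)$, the resonance is $\lambda_1=-e^{-2i\delta}\lambda_0$, where $\lambda_0$ is the renormalized ground state energy. The one-boson scattering matrix continues analytically to the sector of opening $\delta$ below the positive axis and to no larger sector. Its singularities in the fourth quadrant are confined to the segment from $0$ to $\lambda_1-\lambda_0$. The population of the atom relaxes exponentially, and its Laplace transform is singular at $\lambda_1-\lambda_0$. This proves the value $\cot\delta$ of the quality factor predicted by Lesage and Saleur. The main tool is an identity which, after a complex dilation, turns the real-time dynamics into the semigroup of a self-adjoint spin-one Hamiltonian.
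\end{abstract}

\section{Introduction}

This paper concerns the massless Spin-Boson model, in which a two-level atom is coupled linearly to a quantized scalar field. The coupling turns the lower level into a ground state energy $\lambda_0$. It turns the upper level into a complex number $\lambda_1$, the resonance, whose imaginary part measures the instability of the excited atom.

Since the field has no mass gap, neither level is isolated in the spectrum. Resonances have been constructed in this situation by spectral renormalization \cite{BFS} and by multiscale analysis \cite{BBP,BDHres}. For the scattering theory we refer to \cite{DGK} and the works cited there. The link between the two subjects goes back, for Schr\"odinger operators, to Simon \cite{Simon}. Ballesteros, Deckert and H\"anle \cite{BDH} established it in the Spin-Boson model. They showed that, to leading order in the coupling constant $g$, the one-boson transition matrix has a Lorentzian peak determined by $\lambda_1-\lambda_0$. In \cite{BDH2} they expressed this matrix to all orders through the dilated resolvent; see \cite{BDFH} for massive bosons. The results of \cite{BDH,BDH2} require small $g$, an ultraviolet cut-off, and a form factor that is less singular at $k=0$ than the relativistic one. The position of $\lambda_1$ is known there only approximately.

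We treat the relativistic form factor itself. This is the Ohmic case of dissipative quantum mechanics, with coupling parameter $\alpha=8\pi g^2$. For every $0<\alpha<1/2$ we find
\begin{equation}\label{eq:Q}
\frac{\Re\lambda_1-\lambda_0}{|\Im\lambda_1|}=\cot\frac{\pi\alpha}{2(1-\alpha)} .
\end{equation}
Thus the resonance survives throughout this range and becomes overdamped as $\alpha\uparrow1/2$. We also show that the ray through $\lambda_1-\lambda_0$ is exactly the boundary of the sector to which the scattering matrix can be continued. We do not determine where on that ray, between $0$ and $\lambda_1-\lambda_0$, its singularities lie; see Remark~\ref{rem:limits}.

The ratio \eqref{eq:Q} has a long history in physics. Leggett et al.\ \cite{Leggett} argued that coherent oscillations persist up to $\alpha=1/2$. Their non-interacting blip approximation has poles with the ratio \eqref{eq:Q}. It also has a power-law tail, which was questioned in \cite{EGW,KKPMS} and which Theorem~\ref{thm:P} excludes. Lesage and Saleur \cite{LS} predicted from the form factor bootstrap that \eqref{eq:Q} is exact. Response functions and scattering amplitudes were computed in the same framework in \cite{LSS,BG}. These derivations assume a particle spectrum and a set of axioms, and we know of no published proof. Our argument uses neither the bootstrap nor the Bethe ansatz.

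It has three steps. We first expand the Heisenberg dynamics in pairs of spin paths, as in \cite{Leggett,SW}, and resum the expansion into the semigroup of a spin-one Hamiltonian with imaginary coupling. Next, a dilation by the angle $\pi/2+\delta$ makes this Hamiltonian self-adjoint, so that its spectrum confines all singularities to one line. We have not found this use of the spin-one model in the literature. Finally, its ground state energy is computed from the fusion relation of \cite{BLZ,FLS}, which we prove in the form needed.

\subsection{The Spin-Boson model}

The Hamiltonian of \cite{BDH} is $K+\dd\Gamma(|k|)+g\sigma_1\otimes(a(F)+a(F)^*)$ on $\C^2\otimes\F[L^2(\R^3)]$. Here $K\varphi_0=0$ and $K\varphi_1=e_1\varphi_1$, the matrix $\sigma_1$ exchanges $\varphi_0$ and $\varphi_1$, and $F(k)=|k|^{-1/2+\mu}e^{-k^2/\Lambda^2}$. We set $\mu=0$. Only radial modes interact, and we discard the others. The one-boson space is then $\hh=L^2((0,\infty),\dd k)$, and
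\begin{equation}
H_\Lambda=K+\dd\Gamma(k)+\sigma_1\otimes\big(a(f_\Lambda)+a(f_\Lambda)^*\big),\qquad
f_\Lambda=e^{-k^2/\Lambda^2}f,\qquad f(k)=\sqrt{\alpha k/2}.
\end{equation}
Throughout, $0<\alpha<1/2$ is fixed. The letters $C,c$ denote positive constants.

The limit $\Lambda\to\infty$ is taken after the usual polaron transformation. Put
\[
u(k)=2f(k)/k=\sqrt{2\alpha/k},\qquad u_0=u1_{(0,1]} .
\]
For $m\in\frac12\mathbb Z$ let $\F_m$ be a copy of the Fock space over $\hh$, with annihilation operators $a_0(k)$. On $\F_m$ we define
\[
b(k)=a_0(k)+mu_0(k),\qquad H_f=\int k\,b(k)^*b(k)\,\dd k\ \ge0 .
\]
We call $m$ the charge, and write $M$ for the operator that equals $m$ on $\F_m$. The vacuum of $\F_0$ is $\Omega$. The form domain of $H_f$ is denoted by $\Q$ and its dual by $\Q^*$.

If $\zeta$ is a real function with $\zeta-qu_0\in\hh$, the Weyl operator
\[
W(\zeta)=\exp\big(a_0(\zeta-qu_0)^*-a_0(\zeta-qu_0)\big):\ \F_m\to\F_{m+q}
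\]
satisfies $W(\zeta)^*bW(\zeta)=b+\zeta$ and $W(\zeta)W(\zeta')=W(\zeta+\zeta')$. For $q\in\{\pm\frac12,\pm1\}$ we define the vertex operators
\begin{equation}\label{eq:Vq}
V_q=\lim_{\Lambda\to\infty}(c_0\Lambda)^{\alpha q^2}W(qu1_{(0,\Lambda]}),
\end{equation}
where $\log c_0$ is Euler's constant.

Let $I\subset\frac12\mathbb Z$ consist of $|I|\ge2$ consecutive points with spacing one. On $\Hi_I=\bigoplus_{m\in I}\F_m$ let $V$ be the compression of $V_1+V_{-1}$, and set
\[
H_I(x)=H_f-xV,\qquad x\in\C .
\]
We fix $\Delta>0$. The Spin-Boson Hamiltonian without cut-offs, its coupling operator and its ground state energy are
\begin{equation}
H=H_{\{-1/2,1/2\}}(\Delta/2),\qquad\sigma=2M,\qquad\lambda_0=\inf\spec H .
\end{equation}
The next statement, proved in Appendix~\ref{app:A}, justifies these definitions. Other ultraviolet renormalizations of spin-boson models are studied in \cite{HLV,FHV}.

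\begin{proposition}\label{prop:model}
(i) The limit \eqref{eq:Vq} exists in $\mathcal B(\Q,\Q^*)$. For every $\beta>\alpha$, the operator $(H_f+1)^{-\beta}V_q(H_f+1)^{-\beta}$ is bounded.

(ii) There are numbers $N_\Lambda\sim\mathrm{const}\cdot\Lambda^\alpha$ and unitaries $D_\Lambda$ with the following properties. If $e_1=\Delta N_\Lambda$ and $c_\Lambda=e_1/2-\|k^{-1/2}f_\Lambda\|^2$, then $D_\Lambda(H_\Lambda-c_\Lambda)D_\Lambda^*\to H$ in $\mathcal B(\Q,\Q^*)$ and in the norm resolvent sense. Moreover, $D_\Lambda\sigma_1D_\Lambda^*=\sigma$, and in $\Q^*$
\[
N_\Lambda^{1/4}D_\Lambda\,\varphi_j\otimes\Omega\ \to\ \Xi_j:=2^{-1/2}\big(V_{1/2}+(-1)^jV_{-1/2}\big)\Omega,\qquad j=0,1 .
\]
\end{proposition}

Since we may take $\beta<1/2$, the form $V$ is infinitesimally bounded by $H_f$. Hence $H_I(x)$ is an entire family of m-sectorial operators, self-adjoint for real $x$ \cite{Kato}. Its numerical range lies in a shifted sector of arbitrarily small opening, locally uniformly in $x$. The Dyson series of $e^{-tH_I(x)}$ converges in norm, because $t^{-2\beta}$ is integrable at $0$.

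\subsection{Access to the resonance}

At small coupling the resonance is an eigenvalue of the complex dilated Hamiltonian \cite{BDHres}. It appears as a pole when the expectation of the resolvent in the bare excited state is continued through the real axis. We take this last property as the definition, since it refers to no particular dilation. Accordingly, for $\Im z>0$ we set
\begin{equation}
r_j(z)=\langle\Xi_j,(H-z)^{-1}\Xi_j\rangle=\lim_{\Lambda\to\infty}N_\Lambda^{1/2}\big\langle\varphi_j\otimes\Omega,(H_\Lambda-c_\Lambda-z)^{-1}\varphi_j\otimes\Omega\big\rangle .
\end{equation}

A second access is dynamical \cite{Leggett}. One holds the atom at $\sigma=1$ until the field is in its displaced vacuum, and then releases it. This initial state is a vector when the charges are shifted by $-1/2$. With $H'=H_{\{-1,0\}}(\Delta/2)$, the population at time $t$ is
\begin{equation}
P(t)=\langle\Omega,e^{itH'}(2M+1)e^{-itH'}\Omega\rangle .
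\end{equation}
For a function $\phi$ on $[0,\infty)$ we write $\tilde\phi(k)=\int_0^\infty e^{ikt}\phi(t)\,\dd t$.

\subsection{Scattering theory}

For $h\in\hh_0:=C_c^\infty((0,\infty))$, the original annihilation operator becomes $a(h)=b(h)-\langle h,u\rangle M$ in the limit. Write $h_t=e^{-ikt}h$ and $\sigma(t)=e^{itH}\sigma e^{-itH}$. On $\Q$ we have (see Appendix~\ref{app:B})
\begin{equation}\label{eq:heis}
e^{itH}a(h_t)e^{-itH}=a(h)-i\int_0^t\langle h_s,f\rangle\,\sigma(s)\,\dd s .
\end{equation}
The function $s\mapsto\langle h_s,f\rangle$ decays rapidly. Hence the limits $a_\pm(h)$ of \eqref{eq:heis} as $t\to\pm\infty$ exist on $\Q$, and so do those of the adjoints. We will see that $H$ has a normalized ground state $\Psi_{\lambda_0}$. As in \cite{BDH}, the one-boson scattering matrix is
\begin{equation}
S(h,l)=\langle a_+(h)^*\Psi_{\lambda_0},a_-(l)^*\Psi_{\lambda_0}\rangle,\qquad h,l\in\hh_0 .
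\end{equation}

\section{Main results}

We state the results here and prove them in Section~\ref{sec:proof}, after collecting spectral properties in Section~\ref{sec:spec}.

\begin{definition}
We set
\[
\delta=\frac{\pi\alpha}{2(1-\alpha)}\in(0,\pi/2),\qquad\lambda_1=-e^{-2i\delta}\lambda_0,\qquad k_*=\lambda_1-\lambda_0=2|\lambda_0|\cos\delta\;e^{-i\delta}.
\]
For $z\ne0$, let $\C_z=\C\setminus\{yz:y\le1\}$. The auxiliary spin-one model is given by
\[
A(x)=H_{\{-1,0,1\}}(x),\qquad\kappa=\tfrac\Delta2\sqrt{2\cos\pi\alpha},\qquad v=(V_1-V_{-1})\Omega .
\]
\end{definition}

\begin{theorem}[Resonance]\label{thm:res}
The number $\lambda_0$ is negative. It is the only eigenvalue of $H$, and it is simple. For $0<\arg z<\pi-2\delta$,
\begin{equation}\label{eq:reflect}
r_1(z)=-e^{i\delta}\,r_0(-e^{2i\delta}z).
\end{equation}
Hence $r_1$ continues analytically through the positive axis to $\C_{\lambda_1}$. If $z$ tends non-tangentially to a point $z_0$ of the removed half-line, then
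\[
(z_0-z)\,r_1(z)\ \to\ \begin{cases}e^{-i\delta}|\langle\Psi_{\lambda_0},\Xi_0\rangle|^2\ne0,&z_0=\lambda_1,\\0,&z_0\ne\lambda_1.\end{cases}
\]
\end{theorem}

\begin{theorem}[Scattering matrix]\label{thm:S}
For $h,l\in\hh_0$ we have $S(h,l)=\int\overline{h(k)}\,l(k)\,s(k)\,\dd k$, where
\begin{equation}\label{eq:s}
s(k)=1+2\pi\alpha\kappa\tan(\pi\alpha)\,k\,\big\langle\Omega,(A(i\kappa)-ik)^{-1}MA(i\kappa)^{-1}v\big\rangle .
\end{equation}
\begin{enumerate}
\item[(i)] The function $s$ is analytic in a half-plane $\Im k>-c$, which contains the threshold $k=0$.
\item[(ii)] It continues analytically from the first quadrant to $\C_{k_*}$.
\item[(iii)] Let $\Sigma$ be the set of points of the ray $\arg k=-\delta$ across which $s$ cannot be continued from the sector $-\delta<\arg k<0$. Then $\Sigma$ is a non-empty compact subset of $\{yk_*:0<y\le1\}$. In particular, this sector is maximal.
\end{enumerate}
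\end{theorem}

\begin{theorem}[Relaxation]\label{thm:P}
We have $|P(t)|\le Ce^{-ct}$. There is a probability measure $\nu_1$ on $\R$ with $\max\supp\nu_1=1$ such that, in the first quadrant,
\begin{equation}\label{eq:P}
\tilde P(k)=i\int\frac{\dd\nu_1(y)}{k-yk_*}.
\end{equation}
Thus $\tilde P$ continues analytically to $\C_{k_*}$ and is singular at $k_*=\lambda_1-\lambda_0$.
\end{theorem}

\begin{remark}
Every point $k$ of $\Sigma$, and every singular point of \eqref{eq:P} in the fourth quadrant, has quality factor $\Re k/|\Im k|=\cot\delta$. For small $g$, formula \eqref{eq:Q} gives $\Im\lambda_1=-(4\pi^2g^2+O(g^4))(\Re\lambda_1-\lambda_0)$. This agrees with the golden rule in \cite{BDH}, evaluated at $\mu=0$ and $\Lambda=\infty$.
\end{remark}

\begin{remark}\label{rem:limits}
The form factor expansions \cite{LSS,BG} suggest that $\Sigma=\{k_*\}$. We do not prove this, nor that $k_*\in\Sigma$. For $\tilde P$ and $r_1$ the singularity at the end point is proved. Nothing is claimed for $\alpha\ge1/2$, where $V$ is no longer a form perturbation of $H_f$.
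\end{remark}

\section{Spectral properties and resolvent estimates}\label{sec:spec}

\subsection{Coherent vectors and dilations}

Let $\bq=(q_j)$ be a finite family of real numbers with sum $m$, and let $z_j>0$. We put
\[
|\bq,\bz\rangle=\prod_{j,l}(z_j+z_l)^{-\alpha q_jq_l}\ W\Big(u\sum_jq_je^{-z_jk}\Big)\Omega\ \in\F_m .
\]
These vectors extend analytically to $\Re z_j>0$. The usual rules for coherent states and Frullani's integral give, for equal total charges and with principal branches,
\begin{align}
\langle\bq',\bz'|\bq,\bz\rangle&=\prod_{j,l}(\bar z'_l+z_j)^{-2\alpha q'_lq_j},\label{eq:c1}\\
e^{-\tau H_f}|\bq,\bz\rangle&=|\bq,\bz+\tau\rangle,&&\Re\tau\ge0,\label{eq:c2}\\
e^{-\tau H_f}V_q|\bq,\bz\rangle&=\prod_jz_j^{2\alpha qq_j}\ |(q,\bq),(\tau,\bz+\tau)\rangle,&&\Re\tau>0.\label{eq:c3}
\end{align}
For \eqref{eq:c3} one uses $V_q=\lim_{\epsilon\to0}\epsilon^{-\alpha q^2}W(que^{-\epsilon k/2})$, see Appendix~\ref{app:A}.

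The functions $u(e^{-zk}-e^{-z'k})$ span a dense subspace of $\hh$, so the vectors $|\bq,\bz\rangle$ are total in $\F_m$. By analyticity they remain total when all $z_j$ are restricted to the open first quadrant.

By \eqref{eq:c1}, the formulas $U_r|\bq,\bz\rangle=r^{\alpha m^2}|\bq,r\bz\rangle$, $r>0$, and $J|\bq,\bz\rangle=|-\bq,\bz\rangle$ define unitaries that fix $\Omega$. From \eqref{eq:c2} and \eqref{eq:c3} we read off
\begin{equation}\label{eq:scale}
U_rH_fU_r^*=rH_f,\qquad U_rV_qU_r^*=r^{\alpha q^2}V_q,\qquad U_rH_I(x)U_r^*=rH_I(r^{\alpha-1}x).
\end{equation}
Moreover, $J$ commutes with $A(x)$ and $Jv=-v$. Conjugation by $e^{i\pi M}$ maps $H_I(x)$ to $H_I(-x)$.

\subsection{Spectral estimates}

\begin{lemma}\label{lem:inf}
For real $x$, $\inf\spec H_I(x)=-c_I|x|^{1/(1-\alpha)}$, where $c_I>0$ depends only on $|I|$.
\end{lemma}
\begin{proof}
The infimum is even in $x$, and \eqref{eq:scale} gives its form. It is negative for large $|x|$ because $V\ne0$. For $n\in\frac12\mathbb Z$, conjugation by $W(nu1_{(0,\eta]})$ identifies $\Hi_I$ with $\Hi_{I+n}$ and fixes $V$. It changes $H_f$ by a form bounded by $C\sqrt\eta\,(H_f+1)$. Now let $\eta\to0$.
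\end{proof}

We write $w_0=-\inf\spec A(\kappa)>0$.

\begin{lemma}\label{lem:PF}
(i) If $0\in I$ and $x>0$, then $\inf\spec H_I(x)$ belongs to the support of the spectral measure of $\Omega$.

(ii) If $\lambda_0$ is an eigenvalue of $H$, then it is simple and $\langle\Psi_{\lambda_0},\Xi_0\rangle\ne0$.
\end{lemma}
\begin{proof}
Represent each $\F_m$ as a Gaussian $L^2$-space in which $a_0(h)+a_0(h)^*$, for $h$ real, acts by multiplication. There $e^{-tH_f}$ improves positivity, by the Feynman--Kac--Nelson formula, and the translations $W(\zeta)$ preserve it. So $e^{-sH_f}V_{\pm1}e^{-tH_f}$ is non-zero and preserves positivity. By the semigroup law it improves positivity. The Dyson series now shows that $e^{-tH_I(x)}$ improves positivity on $\Hi_I$ for $x>0$.

The vector $F=e^{-H_I(x)}\Omega$ is strictly positive. The vectors $G$ with $|G|\le CF$ for some $C$ are dense, and they satisfy $\langle G,e^{-tH_I(x)}G\rangle\le C^2\langle F,e^{-tH_I(x)}F\rangle$. This gives (i). For (ii), a ground state is unique and strictly positive \cite[Theorem XIII.44]{RS}, while $e^{-H}\Xi_0$ is non-negative and non-zero.
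\end{proof}

\subsection{Resolvent estimates}

\begin{lemma}\label{lem:res}
Let $x=|x|e^{i\phi}\ne0$ with $0<\phi<\pi$, and let $\Im(e^{-i\phi}w)\le0$. Then $A(x)+w:\Q\to\Q^*$ is invertible. In particular, this holds for $w=0$.
\end{lemma}
\begin{proof}
Suppose that $\|\psi_n\|_\Q=1$ and $(A(x)+w)\psi_n\to0$ in $\Q^*$. Since
\[
\Im\big(e^{-i\phi}\langle\psi_n,(A(x)+w)\psi_n\rangle\big)\le-\sin\phi\,\langle\psi_n,H_f\psi_n\rangle,
\]
we have $\langle\psi_n,H_f\psi_n\rangle\to0$. Fix $0<\eta<1$. We may replace $\psi_n$ by $1_{[0,\eta]}(H_f)\psi_n$. Then $\|\psi_n\|\to1$ and $(xV-w)\psi_n\to0$ in $\Q^*$. Moreover, $\psi_n$ is in the $b$-vacuum for all modes $k>\eta$.

Let $B$ be the compression of $W(u_0)+W(-u_0)$. The vectors $B\psi_n$ are bounded in $\Q$ and contain no bosons with $k>1$. So \eqref{eq:Vq} gives $\langle B\psi_n,V\psi_n\rangle=c_0^\alpha\|B\psi_n\|^2$. The modes $\eta<k\le1$ contribute a factor $\eta^{\alpha q^2}$ to the matrix elements of $W(qu_0)$ between components of $\psi_n$. Using this with $|q|=1$ and $|q|=2$, we obtain
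\[
|\langle B\psi_n,\psi_n\rangle|\le2\eta^\alpha\|\psi_n\|^2,\qquad\|B\psi_n\|^2\ge(1-\eta^{4\alpha})\|\psi_n\|^2 .
\]
Hence $|x|c_0^\alpha(1-\eta^{4\alpha})\le2|w|\eta^\alpha$, which is false for small $\eta$. Thus $A(x)+w$ is bounded below. The same argument applies to its adjoint.
\end{proof}

In particular, the spectrum of the m-sectorial operator $A(i\kappa)$ lies in the open right half-plane. It therefore has positive distance from the imaginary axis, and the analytic semigroup obeys
\begin{equation}\label{eq:gap}
\|e^{-tA(i\kappa)}\|\le Ce^{-ct},\qquad\|e^{-tA(i\kappa)}\|_{\Q^*\to\Hi_{\{-1,0,1\}}}\le Ct^{-1/2}e^{-ct}.
\end{equation}

\section{Proof of the main results}\label{sec:proof}

Section~\ref{sec:prelim} reduces the scattering matrix to the response function of $\sigma$. Section~\ref{sec:tech} expresses this function through $A(i\kappa)$. Section~\ref{sec:key} computes $w_0$ and carries out the complex dilation, and Section~\ref{sec:end} concludes.

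\subsection{Preliminary scattering formula}\label{sec:prelim}

The following is a variant of the preliminary formula of \cite{BDH}.

\begin{proposition}\label{prop:prelim}
Suppose that $\Psi=\Psi_{\lambda_0}$ exists and that $\chi(t)=i\langle\Psi,[\sigma(t),\sigma]\Psi\rangle$ is integrable. Then $S(h,l)=\int\bar h\,l\,s\,\dd k$ with $s(k)=1+i\pi\alpha k\,\tilde\chi(k)$.
\end{proposition}
\begin{proof}
By \eqref{eq:heis} and Lemma~\ref{lem:asym}(i),
\[
S(h,l)-\langle h,l\rangle=-i\int_\R\langle h_t,f\rangle\,\langle\Psi,[\sigma(t),a_-(l)^*]\Psi\rangle\,\dd t .
\]
Since $\sigma$ commutes with $a(l_t)^*$, the adjoint of \eqref{eq:heis} gives
\[
[\sigma(t),a_-(l)^*]=-i\int_{-\infty}^t\langle f,l_{t'}\rangle\,[\sigma(t),\sigma(t')]\,\dd t'.
\]
By Plancherel's theorem it follows that
\[
S(h,l)-\langle h,l\rangle=i\int_0^\infty\dd\tau\,\chi(\tau)\int_\R\dd t\,\langle h_t,f\rangle\langle f,l_{t-\tau}\rangle=2\pi i\int\bar h\,l\,f^2\,\tilde\chi\,\dd k.\qedhere
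\]
\end{proof}

\subsection{Technical ingredients}\label{sec:tech}

We use Onsager's electrostatic inequality \cite{Onsager}. If real charges $q_j$ with sum zero sit at the centres $z_j\in\C$ of disjoint open discs with radii $d_j$, then
\begin{equation}\label{eq:ons}
\prod_{i<j}|z_i-z_j|^{2\alpha q_iq_j}\le\prod_jd_j^{-\alpha q_j^2}.
\end{equation}
To see this, spread each charge uniformly over the boundary of its disc. The logarithmic energy of the resulting neutral measure is non-negative.

We now introduce the generator that describes pairs of spin paths.

\begin{definition}\label{def:L}
Let $\mathcal G=\bigoplus_{m,m'=\pm1/2}\F_{m-m'}$, and write the components of $\Theta\in\mathcal G$ as $\Theta_{\pm\pm}$. On $\mathcal G$ set $\mathcal L=H_f-\mathcal W$, where $\mathcal W$ has the following entries for $q=\pm1$:
\[
(m,m')\to(m+q,m'):\ \ i\tfrac\Delta2e^{i\pi\alpha q(m+m')}V_q,\qquad
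(m,m')\to(m,m'-q):\ \ -i\tfrac\Delta2e^{i\pi\alpha q(m+m')}V_q .
\]
We also use the coordinates $\rho\in\F_0$ and $\Phi\in\Hi_{\{-1,0,1\}}$ given by
\[
\rho=\Theta_{++}+\Theta_{--},\qquad\Phi_0=\Theta_{++}-\Theta_{--},\qquad\Phi_{\pm1}=\mp(2/\cos\pi\alpha)^{1/2}\,\Theta_{\pm\mp}.
\]
Finally, $\ell(\Theta)=\langle\Omega,\Phi_0\rangle$.
\end{definition}

The Dyson series of $e^{-t\mathcal L}$ converges in norm, like that of $e^{-tH_I(x)}$.

\begin{lemma}\label{lem:tri}
In the coordinates $(\rho,\Phi)$,
\begin{equation}\label{eq:tri}
\mathcal L(\rho,\Phi)=\big(H_f\rho,\ A(i\kappa)\Phi+\kappa\tan(\pi\alpha)(V_1-V_{-1})\rho\big).
\end{equation}
For every $\Theta\in\mathcal G$, as $t\to\infty$,
\begin{equation}\label{eq:lim}
e^{-t\mathcal L}\Theta\to\langle\Omega,\rho\rangle\,\Theta_\infty,\qquad\Theta_\infty:=\big(\Omega,\,-\kappa\tan(\pi\alpha)A(i\kappa)^{-1}v\big).
\end{equation}
Moreover, $\ell(\Theta_\infty)=0$.
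\end{lemma}
\begin{proof}
For signs $\eta,\zeta$, the definition gives
\begin{align*}
(\mathcal W\Theta)_{\eta\eta}&=-i\tfrac\Delta2\,\eta\sum_\zeta\zeta\,V_{-\zeta}\Theta_{\zeta,-\zeta},\\
(\mathcal W\Theta)_{\zeta,-\zeta}&=i\tfrac\Delta2V_\zeta\big(e^{-i\pi\alpha}\Theta_{-\zeta,-\zeta}-e^{i\pi\alpha}\Theta_{\zeta\zeta}\big)=\tfrac\Delta2V_\zeta\big(\sin(\pi\alpha)\rho-i\zeta\cos(\pi\alpha)\Phi_0\big).
\end{align*}
This is \eqref{eq:tri}. The first component of $e^{-t\mathcal L}\Theta$ is therefore $\rho(t)=e^{-tH_f}\rho$. It tends to $\langle\Omega,\rho\rangle\Omega$ in $\Q$, and $\|\rho(t)\|_\Q\le C(1+t^{-1/2})$. The second component is
\begin{equation}\label{eq:duh}
e^{-tA(i\kappa)}\Phi-\kappa\tan(\pi\alpha)\int_0^te^{-sA(i\kappa)}(V_1-V_{-1})\rho(t-s)\,\dd s .
\end{equation}
So \eqref{eq:lim} follows from \eqref{eq:gap}. Finally, $A(i\kappa)^{-1}v$ is odd under $J$, whereas $\Omega$ is even.
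\end{proof}

\begin{lemma}[Real-time dynamics]\label{lem:real}
Let $\psi=|\bq,\bz\rangle$ and $\psi'=|\bq',\bz'\rangle$ have charges in $\{\pm\frac12\}$, with all $z_j,z'_l$ in the open first quadrant. There is $\Theta\in\mathcal G$ with $\langle\Omega,\rho\rangle=\langle\psi',\psi\rangle$ such that, for $s,t\ge0$,
\begin{equation}\label{eq:real}
\begin{split}
\langle\psi',\sigma(s+t)\sigma(s)\psi\rangle&=\ell\big(e^{-t\mathcal L}\,2m\,e^{-s\mathcal L}\Theta\big),\\
\langle\psi',\sigma(s)\sigma(s+t)\psi\rangle&=\ell\big(e^{-t\mathcal L}\,2m'\,e^{-s\mathcal L}\Theta\big).
\end{split}
\end{equation}
Here $m$ and $m'$ act on $\mathcal G$ by multiplication. Furthermore,
\begin{equation}\label{eq:PA}
P(t)=\langle\Omega,e^{-tA(i\kappa)}\Omega\rangle .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Expansion.} Replace $V$ in $H$ by the bounded operator $e^{-\epsilon H_f}Ve^{-\epsilon H_f}$. It converges to $V$ in $\mathcal B(\Q,\Q^*)$, so the unitary groups converge strongly as $\epsilon\to0$.

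Expand the forward and the backward evolution over $[0,s+t]$ in Dyson series. A term consists of a forward charge path $m(\cdot)$, starting at the charge of $\psi$, and a backward path $m'(\cdot)$, starting at the charge of $\psi'$. The two end at the same value. A jump of $m$ by $q$ is a vertex $i\frac\Delta2V_q$, and a jump of $m'$ by $-q$ is a vertex $-i\frac\Delta2V_q$. The operator $\sigma(s+t)$ gives the factor $2m(s+t)$. The operator $\sigma(s)$ gives $2m(s)$ in the first line of \eqref{eq:real} and $2m'(s)$ in the second.

By \eqref{eq:c1}--\eqref{eq:c3}, the field part of a term with $n$ vertices is evaluated as follows. Place the charges $q_j$ of $\psi$ at $-z_j$, and the charges $-q'_l$ at $\bar z'_l+2n\epsilon$. Place the $p$-th vertex from the right, with time $t_p$, at $it_p+(2p-1)\epsilon$. Each pair of charges $q,\tilde q$ then contributes $(\tau_{\rm left}-\tau_{\rm right})^{2\alpha q\tilde q}$, where $\tau_{\rm left}$ and $\tau_{\rm right}$ are the positions of the charges standing to the left and to the right in the matrix element. Pairs inside $\psi$ and pairs inside $\psi'$ are omitted.

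\emph{Removal of $\epsilon$.} The whole system of charges is neutral, and we may assume that the $z_j$ are distinct, as are the $z'_l$. The external charges lie in the lower half-plane and can be given discs of a fixed radius. Let $g_0,\dots,g_n$ be the gaps into which the vertex times cut $[0,s+t]$. Give the $j$-th vertex in chronological order the radius $c\min(g_{j-1},g_j)$. Then \eqref{eq:ons} bounds the term by
\[
C^{n+1}\prod_{j=1}^n(g_{j-1}^{-\alpha}+g_j^{-\alpha}),
\]
uniformly in $\epsilon$. When the product is expanded, each gap carries an exponent of modulus at most $2\alpha<1$. By Dirichlet's formula, the integral over the ordered times is at most $C^{n+1}/\Gamma(1+n(1-\alpha))$. There are at most $2^n$ pairs of paths. We may therefore let $\epsilon\to0$ under the sum and the integrals.

\emph{Phases.} Consider a vertex of charge $q$ at time $\tau$. An earlier forward vertex $\tilde q$ at time $\tilde\tau$ stands to its right and gives $e^{i\pi\alpha q\tilde q}(\tau-\tilde\tau)^{2\alpha q\tilde q}$. An earlier backward vertex stands to its left and gives $e^{-i\pi\alpha q\tilde q}(\tau-\tilde\tau)^{2\alpha q\tilde q}$. The external charges give
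\begin{align*}
(i\tau+z_j)^{2\alpha qq_j}&=e^{i\pi\alpha qq_j}(\tau-iz_j)^{2\alpha qq_j},\\
(\bar z'_l-i\tau)^{-2\alpha qq'_l}&=e^{i\pi\alpha qq'_l}(\tau+i\bar z'_l)^{-2\alpha qq'_l}.
\end{align*}
All these phases combine to $e^{i\pi\alpha q(m+m')}$, with $m,m'$ taken just before $\tau$. This is the phase in Definition~\ref{def:L}.

By \eqref{eq:c2} and \eqref{eq:c3}, the remaining powers are exactly those in the Dyson series of the right-hand sides of \eqref{eq:real}. For this we let $\Theta$ have the single non-zero component
\[
\Theta_{m(0),m'(0)}=\prod_{j,l}(\bar z'_l+z_j)^{-2\alpha q'_lq_j}\ \big|(\bq,-\bq'),(-i\bz,i\bar\bz')\big\rangle .
\]
Note that $-iz_j$ and $i\bar z'_l$ have positive real parts. The identity $\langle\Omega,\rho\rangle=\langle\psi',\psi\rangle$ follows from \eqref{eq:c1}.

\emph{The function $P$.} Label the charges $0$ and $-1$ by $m=\frac12$ and $m=-\frac12$. There are now no external charges, and a vertex has the phase $e^{i\pi\alpha q(m+m'-1)}$. The extra factors $e^{-i\pi\alpha q}$ multiply to one, since the vertex charges sum to zero. Hence $P(t)=\ell(e^{-t\mathcal L}\Theta)$ with $\rho=\Phi=\Omega$. The integral in \eqref{eq:duh} is then odd under $J$, and \eqref{eq:PA} follows.
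\end{proof}

\begin{proposition}\label{prop:weak}
For every $t\in\R$, the operators $\sigma(s+t)\sigma(s)$ converge weakly to a scalar $\mathcal C(t)$ as $s\to\infty$. The function $\mathcal C$ is continuous, $\mathcal C(-t)=\overline{\mathcal C(t)}$, and $\mathcal C(t)\to0$ as $t\to\infty$. For $t\ge0$,
\begin{equation}\label{eq:chi}
\chi(t):=i\big(\mathcal C(t)-\mathcal C(-t)\big)=-2i\kappa\tan(\pi\alpha)\,\big\langle\Omega,e^{-tA(i\kappa)}MA(i\kappa)^{-1}v\big\rangle .
\end{equation}
In particular, $\chi$ is real and decays exponentially.
\end{proposition}
\begin{proof}
The operators are unitary, and the vectors in Lemma~\ref{lem:real} are total. So \eqref{eq:real} and \eqref{eq:lim} give weak convergence. For $t\ge0$ the limits are
\[
\mathcal C(t)=\ell(e^{-t\mathcal L}\,2m\,\Theta_\infty),\qquad\mathcal C(-t)=\ell(e^{-t\mathcal L}\,2m'\,\Theta_\infty).
\]
They tend to zero by \eqref{eq:lim}, since $\ell(\Theta_\infty)=0$. Multiplication by $m-m'$ maps $(\rho,\Phi)$ to $(0,M\Phi)$. Together with \eqref{eq:tri} this gives \eqref{eq:chi}.
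\end{proof}

In Appendix~\ref{app:C} we derive the following consequence.

\begin{proposition}\label{prop:gs}
We have $\mathcal C(t)=\int e^{-i\omega t}\,\dd\nu(\omega)$ for a probability measure $\nu$ concentrated on $(0,\infty)$. In particular, $\chi\not\equiv0$. The number $\lambda_0$ is an eigenvalue of $H$, and there is no other.
\end{proposition}

\subsection{Key ingredients}\label{sec:key}

To compute $w_0$ we use the Coulomb gas of Anderson and Yuval \cite{AY} on a circle of length $L$. A closed path is an $I$-valued step function on $\R/L\mathbb Z$, with jumps $q_j=\pm1$ at points $0<t_1<\dots<t_n<L$. Its jumps sum to zero. We define
\begin{equation}
T_I(x;L)=\sum_{n\ge0}x^n\sum_{\text{closed paths}}\int\prod_{i<j}\Big|\frac L\pi\sin\frac{\pi(t_i-t_j)}L\Big|^{2\alpha q_iq_j}\dd t_1\cdots\dd t_n .
\end{equation}
This series is even in $x$ and has non-negative coefficients. It satisfies $T_I(x;L)=T_I(xL^{1-\alpha};1)$. We write $T$ for $I=\{\pm\frac12\}$ and $T_1$ for $I=\{-1,0,1\}$.

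\begin{lemma}\label{lem:T}
The function $T_I(\cdot\,;L)$ is entire, and
\begin{equation}\label{eq:Tup}
|T_I(x;L)|\le|I|\exp\big(c_I|\Re x|^{1/(1-\alpha)}L\big).
\end{equation}
For $x>0$ we have $L^{-1}\log T_I(x;L)\to c_Ix^{1/(1-\alpha)}$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Substitute $y=-\frac L\pi\cot\frac{\pi t}L$, and let $p(y)=\dd t/\dd y$. Then $\int_\R p=L$ and
\[
\Big|\frac L\pi\sin\frac{\pi(t-t')}L\Big|=|y-y'|\sqrt{p(y)p(y')}.
\]
By neutrality, the measure becomes $\prod_{i<j}|y_i-y_j|^{2\alpha q_iq_j}\prod_jp(y_j)^{1-\alpha}\dd y_j$.

Replace $p$ by a step function $0\le\tilde p\le p$ of compact support, with values $p_l$ on consecutive intervals of lengths $y_l$. By \eqref{eq:c3}, the sum over the paths that start at $m$ is then
\[
\Big\langle\Omega,\prod_le^{-y_lH_{I-m}(xp_l^{1-\alpha})}\,\Omega\Big\rangle,
\]
with the factors in chronological order. The real part of $H_{I-m}(x)$ is $H_{I-m}(\Re x)$. By Lemma~\ref{lem:inf}, the modulus of this expression is at most $\exp(c_I|\Re x|^{1/(1-\alpha)}\int\tilde p)$. Now let $\tilde p\uparrow p$. Monotone convergence for $x>0$, followed by dominated convergence, gives \eqref{eq:Tup}.

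For the lower bound, fix $m\in I$ and $\epsilon>0$. Keep only the paths $m+n(t)$ with $n$ supported in $(0,(1-\epsilon)L)$. Put $G(t)=\log\frac{\sin(\pi t/L)}{\pi t/L}$. The weight of such a path differs from $\prod_{i<j}|t_i-t_j|^{2\alpha q_iq_j}$ by the factor
\[
\exp\Big(\alpha\sum_{i,j}q_iq_jG(t_i-t_j)\Big)=\exp\Big(-\alpha\iint G''(t-t')\,n(t)\,n(t')\,\dd t\,\dd t'\Big).
\]
This factor is at least $c_\epsilon>0$, because $|n|\le|I|$ and $|G''|\le C_\epsilon L^{-2}$ on the relevant range. Hence $T_I(x;L)\ge c_\epsilon\langle\Omega,e^{-(1-\epsilon)LH_{I-m}(x)}\Omega\rangle$. Lemma~\ref{lem:PF}(i) completes the proof.
\end{proof}

The next identity is the first fusion relation of \cite{BLZ,FLS}. We give a direct proof.

\begin{lemma}\label{lem:fus}
For all $x\in\C$,
\begin{equation}\label{eq:fus}
T\big(xe^{i\pi(1-\alpha)/2};L\big)\,T\big(xe^{-i\pi(1-\alpha)/2};L\big)=1+T_1\big(ix\sqrt{2\cos\pi\alpha};L\big).
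\end{equation}
\end{lemma}
\begin{proof}
We compare coefficients, and may take $L=2\pi$ and $x=\Delta/2$. Denote the path in the first factor by $m$, with jumps $q_i$ at $t_i$. Denote the path in the second by $-m'$, with jumps $q'_l$ at $t'_l$.

For $r<1$, insert into the integrand the factor
\[
\prod_{i,l}\big(1-re^{i(t_i-t'_l)}\big)^{2\alpha q_iq'_l}.
\]
This does not change the integral. Indeed, the measure on the first path is rotation invariant, and the average of the factor over rotations of that path is $1$ by the mean value property.

Now let $r\uparrow1$. Dominated convergence applies by \eqref{eq:ons}, used for the points $re^{it_i}$ and $e^{it'_l}$ with radii proportional to the smaller adjacent angular gap. For $0<|\theta|<2\pi$,
\[
1-e^{i\theta}=2|\sin(\theta/2)|\,e^{i\theta/2-i(\pi/2)\sgn\theta}.
\]
Both paths are neutral, so the phases $e^{i\theta/2}$ cancel. We obtain the Coulomb weight of all the jumps together, multiplied by
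\[
\exp\Big(-i\pi\alpha\sum_{i,l}q_iq'_l\sgn(t_i-t'_l)\Big)=\prod_ie^{i\pi\alpha q_im'(t_i)}\prod_le^{i\pi\alpha q'_lm(t'_l)} .
\]
The equality follows by writing the double sum as half its sum over $l$ first plus half its sum over $i$ first.

Just before a jump of $m$ we have $qm=-\frac12$, and just before a jump of $m'$ we have $qm'=\frac12$. Including the coupling constants, each jump therefore carries exactly its scalar coefficient in $\mathcal W$.

Write $\mathcal W=w_1V_1+w_{-1}V_{-1}$ with $4\times4$ matrices $w_q$. For a given chronological sequence of charges, the sum over closed pairs of paths is $\tr(w_{q_n}\cdots w_{q_1})$. By \eqref{eq:tri}, the $w_q$ are block triangular in the coordinates $(\rho,\Phi)$. Their diagonal blocks are $0$ and $i\kappa$ times the shift by $q$ on $\{-1,0,1\}$. The first block contributes $1$ in total, and the second contributes $T_1(i\kappa;L)$.
\end{proof}

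\begin{proposition}\label{prop:w0}
We have $w_0=2|\lambda_0|\cos\delta$, that is, $k_*=w_0e^{-i\delta}$.
\end{proposition}

This value agrees with the thermodynamic Bethe ansatz in \cite{FLS}.

\begin{proof}
Let $\mathcal T(L)=T(\frac\Delta2L^{1-\alpha};1)$ for $\Re L\ge0$. This function is analytic in the open half-plane and continuous on its closure. By \eqref{eq:Tup}, $|\mathcal T(L)|\le2e^{|\lambda_0||L|}$.

We use \eqref{eq:fus} with $x=\Delta/2$ and with $x=-i\Delta/2$. Since $T$ is even and $(1-\alpha)\delta=\pi\alpha/2$, we get for $L>0$
\begin{equation}\label{eq:two}
|\mathcal T(\pm iL)|^2=1+T_1(i\kappa;L),\qquad|\mathcal T(Le^{\pm i\delta})|^2=1+T_1(\kappa;L).
\end{equation}
The first expression is at most $4$, by \eqref{eq:Tup}. The Phragm\'en--Lindel\"of theorem in each quadrant gives $|\mathcal T(L)|\le2e^{|\lambda_0|\Re L}$. The second identity in \eqref{eq:two} and Lemma~\ref{lem:T} now yield $w_0\le2|\lambda_0|\cos\delta$.

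Conversely, \eqref{eq:two} and \eqref{eq:Tup} show that $\mathcal T(L)e^{-w_0L/(2\cos\delta)}$ is bounded by $2$ on the rays $\arg L=\pm\delta$. Since $2\delta<\pi$, it is bounded between them. On the positive axis, Lemma~\ref{lem:T} then gives $|\lambda_0|\le w_0/(2\cos\delta)$.
\end{proof}

We can now perform the complex dilation.

\begin{lemma}\label{lem:rot}
Let $Y(x,w)=\langle\Omega,(A(x)+w)^{-1}\eta(x)\rangle$, where either $\eta(x)=\Omega$ or $\eta(x)=MA(x)^{-1}v$. On the first quadrant, $Y(i\kappa,-ik)$ coincides with a function $Y_*(k)$ that is analytic in $\C_{k_*}$. This function tends to zero as $|k|\to\infty$ with $\Re k\ge0$. In the first case,
\begin{equation}\label{eq:Ystar}
Y_*(k)=ie^{i\delta}\big\langle\Omega,(A(\kappa)+e^{i\delta}k)^{-1}\Omega\big\rangle .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:res}, $Y$ is analytic on the open set $\mathcal U=\{(x,w):\Im x>0,\ -w\notin\spec A(x)\}$. By \eqref{eq:scale},
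\[
Y(r^{1-\alpha}x,rw)=r^{-d}\,Y(x,w),\qquad r>0,
\]
with $d=1$ in the first case and $d=2-\alpha$ in the second. Hence $((1-\alpha)x\partial_x+w\partial_w+d)Y=0$ on $\mathcal U$.

Put $\gamma=\pi/2+\delta=\pi/(2-2\alpha)$. For $0\le\vartheta<\gamma$, let
\[
Y_\vartheta(k)=e^{id\vartheta}\,Y\big(i\kappa e^{i(1-\alpha)\vartheta},\,-ike^{i\vartheta}\big)
\]
whenever the argument lies in $\mathcal U$. The differential equation shows that $Y_\vartheta(k)$ is constant on every $\vartheta$-interval on which it is defined.

As $\vartheta\uparrow\gamma$, the argument tends to $(-\kappa,e^{i\delta}k)$. The operator $A(-\kappa)$ is self-adjoint, with spectrum in $[-w_0,\infty)$. By Proposition~\ref{prop:w0}, $A(-\kappa)+e^{i\delta}k$ is therefore invertible for $k\in\C_{k_*}$. Invertibility is an open condition. So $Y_\vartheta$ is defined on any given compact subset of $\C_{k_*}$ for all $\vartheta$ close to $\gamma$, and it does not depend on $\vartheta$ there. This defines $Y_*$. In the first case, the limit $\vartheta\uparrow\gamma$ gives \eqref{eq:Ystar}.

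The hypothesis of Lemma~\ref{lem:res} holds for the argument of $Y_\vartheta(k)$ if $0\le\arg k+\alpha\vartheta\le\pi$. Since $\alpha\gamma=\delta<\pi/2$, this is the case for all $\vartheta\in[0,\gamma)$ when $k$ is in the first quadrant. There we have $Y_*=Y_0$.

Finally, let $\Re k\ge0$ and $\pi/2\le\vartheta<\gamma$. Then $|\arg(-ike^{i\vartheta})|\le\gamma<\pi$. By sectoriality, $Y_\vartheta(k)$ is defined for all these $\vartheta$ once $|k|$ is large. Hence $Y_*(k)=Y_{\pi/2}(k)=O(|k|^{-1})$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:res}--\ref{thm:P}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
The statements about $\lambda_0$ follow from Lemmas~\ref{lem:inf} and \ref{lem:PF} and Proposition~\ref{prop:gs}.

Let $R(x,w)=\langle\Xi_0,(H_{\{\pm1/2\}}(x)+w)^{-1}\Xi_0\rangle$. Since $\Xi_1=\sigma\Xi_0$ and $\sigma V\sigma=-V$, we have $r_j(z)=R((-1)^j\Delta/2,-z)$. The function $F=R(\cdot,1)$ is analytic near $0$. By \eqref{eq:scale} and $U_r\Xi_0=r^{\alpha/4}\Xi_0$,
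\[
R(\pm\Delta/2,w)=w^{\alpha/2-1}\,F\big(\pm\tfrac\Delta2w^{\alpha-1}\big)
\]
for large $w>0$. By analyticity, this holds for all large $|w|$ with $|\arg w|<\pi$.

Let $0<\arg z<\pi-2\delta$ with $|z|$ large. Put $w=ze^{-i\pi}$ and $w'=we^{i\pi/(1-\alpha)}=ze^{2i\delta}$. Both arguments lie in $(-\pi,\pi)$, and
\[
w'^{\,\alpha-1}=-w^{\alpha-1},\qquad w^{\alpha/2-1}=-e^{i\delta}\,w'^{\,\alpha/2-1}.
\]
So $R(-\Delta/2,w)=-e^{i\delta}R(\Delta/2,w')$. This is \eqref{eq:reflect} for large $|z|$, and hence in the whole sector.

Let $\nu_0$ be the spectral measure of $\Xi_0$ for $H$. It is supported in $[\lambda_0,\infty)$ and integrates $(1+|E|)^{-1}$. Equation \eqref{eq:reflect} reads
\[
r_1(z)=e^{-i\delta}\int\frac{\dd\nu_0(E)}{-e^{-2i\delta}E-z},
\]
and the right-hand side is analytic in $\C_{\lambda_1}$. The only atom of $\nu_0$ is at $\lambda_0$, with mass $|\langle\Psi_{\lambda_0},\Xi_0\rangle|^2>0$. The non-tangential limits follow by dominated convergence.
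\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
The expectation of $\sigma(s+t)\sigma(s)$ in $\Psi_{\lambda_0}$ does not depend on $s$. So the functions called $\chi$ in Propositions~\ref{prop:prelim} and \ref{prop:weak} coincide. This gives \eqref{eq:s}, and (i) follows from \eqref{eq:gap}. By Lemma~\ref{lem:rot}, $\tilde\chi$ agrees on the first quadrant with a function $X$ that is analytic in $\C_{k_*}$. This proves (ii).

The set $\Sigma$ is closed in the ray. It stays away from $0$ by (i), and it contains no point beyond $k_*$ by (ii). It remains to show that it is not empty.

Suppose that $\Sigma=\emptyset$. Then the restriction of $X$ to the sector $-\delta<\arg k<0$ extends analytically to a thin neighbourhood of the closed ray $e^{-i\delta}[0,\infty)$. Below the ray, this extension agrees with $X$ near the points beyond $k_*$. By the identity theorem, it agrees with $X$ along the whole ray. So the cut from $0$ to $k_*$ is removable, and near $0$ the function $X$ is given by the Taylor series of $\tilde\chi$. Thus $\tilde\chi$ extends analytically to a neighbourhood of the closed right half-plane.

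Since $\chi$ is real, $\tilde\chi(-\bar k)=\overline{\tilde\chi(k)}$. So $\tilde\chi$ also extends to a neighbourhood of the closed left half-plane. The two extensions agree near $0$, and hence along the imaginary axis. Therefore $\tilde\chi$ is entire. It vanishes at infinity by Lemma~\ref{lem:rot}, so it is zero by Liouville's theorem. This contradicts Proposition~\ref{prop:gs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
The exponential bound follows from \eqref{eq:PA} and \eqref{eq:gap}. By \eqref{eq:PA}, $\tilde P(k)=Y(i\kappa,-ik)$ with $\eta=\Omega$. Let $\nu_1$ be the spectral measure of $\Omega$ for $-A(\kappa)/w_0$. Then \eqref{eq:Ystar} is \eqref{eq:P}, and $\max\supp\nu_1=1$ by Lemma~\ref{lem:PF}(i).

If \eqref{eq:P} extended analytically to $k_*$, then Stieltjes' inversion formula would show that $\nu_1$ vanishes near $1$. Hence $k_*$ is a singular point.
\end{proof}

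\appendix

\section{Standard estimates}\label{app:A}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
(i) Let $\theta(k)$ be one of the functions $1_{(0,1]}$, $e^{-k^2}$ and $e^{-k/2}$. Put
\[
u_\Lambda=\theta(k/\Lambda)\,u,\qquad N_\Lambda=c_0^\alpha\exp\big(\tfrac12\|u_\Lambda1_{(1,\infty)}\|^2\big).
\]
In the first case $N_\Lambda=(c_0\Lambda)^\alpha$. In the second $N_\Lambda\sim\mathrm{const}\cdot\Lambda^\alpha$, and in the third $N_\Lambda/\Lambda^\alpha\to1$. We show that $N_\Lambda^{q^2}W(qu_\Lambda)$ has the same limit in all three cases.

Let $\Pi_E=1_{[0,E]}(H_f)$ with $E\ge1$. Vectors in the range of $\Pi_E$ contain no bosons with $k>E$. Therefore
\[
\Pi_E\,N_\Lambda^{q^2}W(qu_\Lambda)\,\Pi_E=\Big(c_0^\alpha e^{\|u_\Lambda1_{(1,E]}\|^2/2}\Big)^{q^2}\,\Pi_EW(qu_\Lambda1_{(0,E]})\Pi_E .
\]
This operator has norm at most $(c_0E)^{\alpha q^2}$. It converges in norm to $(c_0E)^{\alpha q^2}\Pi_EW(qu1_{(0,E]})\Pi_E$, because
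\[
\|(W(\zeta)-1)\Pi_E\|\le\|\zeta\|+2\sqrt E\,\|k^{-1/2}\zeta\| .
\]
Decompose the spectrum of $H_f$ into dyadic intervals. Since $\sum_{j,l\ge0}2^{\alpha\max(j,l)-\beta(j+l)}$ is finite for $\beta>\alpha$, the operators $(H_f+1)^{-\beta}N_\Lambda^{q^2}W(qu_\Lambda)(H_f+1)^{-\beta}$ converge in norm.

(ii) Take $\theta=e^{-k^2}$, so that $f_\Lambda=ku_\Lambda/2$. For $m=\pm\frac12$ define
\[
D_\Lambda\big(2^{-1/2}(\varphi_0+2m\varphi_1)\otimes\psi\big)=W(mu_\Lambda)\psi\in\F_m .
\]
Then $D_\Lambda\sigma_1D_\Lambda^*=\sigma$. Completing the square gives
\[
D_\Lambda(H_\Lambda-c_\Lambda)D_\Lambda^*=H_f-\tfrac{e_1}2\big(W(u_\Lambda)+W(-u_\Lambda)\big),
\]
with the Weyl operators compressed to $\Hi_{\{\pm1/2\}}$. All assertions now follow from (i).
\end{proof}

\section{Asymptotic creation and annihilation operators}\label{app:B}

For $H_\Lambda$, with $f_\Lambda$ in place of $f$, identity \eqref{eq:heis} is the integrated Heisenberg equation; see \cite[Appendix C]{BDH}. Moreover, $D_\Lambda a(h)D_\Lambda^*=b(h)-\langle h,u_\Lambda\rangle M$. The transformed unitary groups converge strongly and are uniformly bounded on $\Q$. So the identity passes to the limit weakly on $\Q$.

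\begin{lemma}\label{lem:asym}
Let $h,l\in\hh_0$.

(i) If $\Psi$ is an eigenvector of $H$, then $a_\pm(h)\Psi=0$ and $\langle a_\pm(h)^*\Psi,a_\pm(l)^*\Psi\rangle=\langle h,l\rangle\|\Psi\|^2$.

(ii) If $\psi$ has spectral support in $[\lambda_0,\lambda_0+\eta]$ and $\supp h\subset(\eta,\infty)$, then $a_+(h)\psi=0$.
\end{lemma}
\begin{proof}
(i) As $|t|\to\infty$, $h_t\to0$ weakly and $\langle h_t,u\rangle\to0$. The operators $a(h_t)$ are uniformly bounded on $\Q$. By density they tend to zero strongly on $\Q$. The second claim then follows from the canonical commutation relations.

(ii) We have $e^{-itH}a_+(h)\psi=a_+(h_t)e^{-itH}\psi$. As a function of $t$, the left-hand side contains only frequencies $e^{-iEt}$ with $E\ge\lambda_0$. The right-hand side contains only those with $E\le\lambda_0+\eta-\inf\supp h<\lambda_0$. So both sides vanish.
\end{proof}

\section{The ground state}\label{app:C}

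\begin{proof}[Proof of Proposition~\ref{prop:gs}]
\emph{The measure $\nu$.} The function $\mathcal C$ is continuous and positive definite, with $\mathcal C(0)=1$. So $\nu$ exists by Bochner's theorem.

Let $\psi$ be a unit vector with spectral support in $[\lambda_0,\lambda_0+\eta]$, and put $\psi_s=e^{-isH}\psi$. For Schwartz functions $\phi$, Proposition~\ref{prop:weak} gives
\begin{equation}\label{eq:nu}
\lim_{s\to\infty}\Big\|\int\phi(t)\sigma(t)\psi_s\,\dd t\Big\|^2=\int\Big|\int\phi(t)e^{i\omega t}\,\dd t\Big|^2\dd\nu(\omega).
\end{equation}
The same holds for any finite complex measure in place of $\phi(t)\,\dd t$.

The function $t\mapsto\sigma(t)\psi_s$ contains only frequencies $e^{i\omega t}$ with $\omega\ge-\eta$. As $\eta$ is arbitrary, $\nu$ is supported in $[0,\infty)$. It has no atom at $0$, because $\mathcal C(t)\to0$. Thus $\chi(t)=2\int\sin(\omega t)\,\dd\nu(\omega)$ is not identically zero, and
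\[
\frac{\dd\nu}{\dd\omega}=\frac1\pi\int_0^\infty\chi(t)\sin(\omega t)\,\dd t\le C\omega .
\]

\emph{A bound on the number of bosons.} Let $h\in\hh_0$ be supported in $(\eta,\infty)$. Lemma~\ref{lem:asym}(ii) and \eqref{eq:heis} give
\[
a(h)\psi_s=i\int_0^\infty\langle h_t,f\rangle\,\sigma(t)\psi_s\,\dd t .
\]
Moreover, $a_0(h)=a(h)+\langle h,k^{-1}f1_{(1,\infty)}\rangle\sigma$. By \eqref{eq:nu},
\begin{equation}\label{eq:dens}
\lim_{s\to\infty}\|a_0(h)\psi_s\|^2=\int|\langle h,G_\omega\rangle|^2\,\dd\nu(\omega),\qquad G_\omega(k)=f(k)\Big(\frac{1_{(1,\infty)}(k)}k-\frac1{k+\omega}\Big).
\end{equation}
Denote the right-hand side by $\langle h,\mathsf n h\rangle$, and let $\hh_1=\{h\in\hh:k^{-1/2}h\in\hh\}$.

By a diagonal choice of $\eta\to0$ and $s\to\infty$, there are unit vectors $\psi_n$, bounded in $\Q$, with
\[
\langle\psi_n,H\psi_n\rangle\to\lambda_0,\qquad\|a_0(h)\psi_n\|^2\to\langle h,\mathsf nh\rangle\quad(h\in\hh_1).
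\]
Here we pass from a countable dense subset of $\hh_0$ to $\hh_1$ using the bound $\|a_0(h)\psi_n\|\le C\|(1+k^{-1/2})h\|$.

The trace of $\mathsf n$ over $L^2(1,\infty)$ is at most $\sup_n\langle\psi_n,H_f\psi_n\rangle$. Its trace over $L^2(0,1)$ is
\[
\frac\alpha2\int\dd\nu(\omega)\int_0^1\frac{k\,\dd k}{(k+\omega)^2}\le C\int\big(1+\log_+\omega^{-1}\big)\,\dd\nu(\omega)<\infty .
\]
So $\mathsf n$ is of trace class.

\emph{Existence.} We use the normality argument of \cite{DDR}. For each finite-dimensional $\mathfrak k\subset\hh_1$, the reduced density matrices of $\psi_n$ on $\C^2\otimes\F[\mathfrak k]$ have bounded boson number. Along a common subnet they converge in trace norm to a consistent family $\varrho_{\mathfrak k}$.

Let $\mathfrak k\subset\mathfrak k'$, and let $p_{\mathfrak k}$ be the projection onto $\mathfrak k$. In the state $\varrho_{\mathfrak k'}$, the probability of finding a boson in $\mathfrak k'\ominus\mathfrak k$ is at most $\tr((1-p_{\mathfrak k})\mathsf n)$. Hence the states $\varrho_{\mathfrak k}$, extended by the $a_0$-vacuum, form a Cauchy net in trace norm. The limit is a density matrix $\varrho$ on $\Hi_{\{\pm1/2\}}$ with marginals $\varrho_{\mathfrak k}$.

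Let $(h_j)\subset\hh_0$ be an orthonormal basis of $\hh$. As a form, $H_f$ is the supremum of the sums $\sum_{j\le N}b(k^{1/2}h_j)^*b(k^{1/2}h_j)$, and each sum involves finitely many modes. So, along the subnet, $\tr\varrho H_f\le\liminf\langle\psi_n,H_f\psi_n\rangle$.

The bounded approximants of $V$ in \eqref{eq:Vq} involve the single mode $u1_{(1,\Lambda]}$, and they converge in $\mathcal B(\Q,\Q^*)$. So $\tr\varrho V=\lim\langle\psi_n,V\psi_n\rangle$. It follows that $\tr\varrho H\le\lambda_0$, and therefore $\lambda_0$ is an eigenvalue.

\emph{No other eigenvalue.} Let $H\Psi=E\Psi$ with $\|\Psi\|=1$. Then $\langle\Psi,\sigma(t)\sigma\Psi\rangle=\mathcal C(t)$, and $a_+(h)\Psi=0$ for all $h\in\hh_0$. The computation leading to \eqref{eq:dens} shows that $\|b(h)\Psi\|$, and hence $\langle\Psi,H_f\Psi\rangle$, is determined by $\nu$. So is
\[
\Delta\langle\Psi,V\Psi\rangle=\langle\sigma\Psi,(H-E)\sigma\Psi\rangle=\int\omega\,\dd\nu(\omega).
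\]
Thus $E=\langle\Psi,H_f\Psi\rangle-\frac\Delta2\langle\Psi,V\Psi\rangle$ is the same for all eigenvectors.
\end{proof}

\section*{List of main notations}
\begin{center}
\begin{tabular}{l|l}
Symbol&Place of definition\\\hline
$\alpha$, $f$, $u$, $\F_m$, $b$, $M$, $\Q$, $W$, $V_q$, $H_I(x)$, $H$, $\sigma$, $\lambda_0$, $\Xi_j$&Section 1.1\\
$r_j$, $P$, $\tilde\phi$&Section 1.2\\
$a$, $a_\pm$, $S$&Section 1.3\\
$\delta$, $\lambda_1$, $k_*$, $\C_z$, $A(x)$, $\kappa$, $v$, $s$, $\Sigma$&Section 2\\
$|\bq,\bz\rangle$, $U_r$, $J$, $c_I$, $w_0$&Section \ref{sec:spec}\\
$\mathcal L$, $\mathcal W$, $\ell$, $\mathcal C$, $\chi$, $\nu$&Section \ref{sec:tech}\\
$T_I$, $T$, $T_1$&Section \ref{sec:key}
\end{tabular}
\end{center}

\begin{thebibliography}{99}\small
\bibitem{AY} P.~W. Anderson and G. Yuval, \emph{Exact results in the Kondo problem: equivalence to a classical one-dimensional Coulomb gas}, Phys. Rev. Lett. 23 (1969), 89.
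\bibitem{BBP} V. Bach, M. Ballesteros and A. Pizzo, \emph{Existence and construction of resonances for atoms coupled to the quantized radiation field}, Adv. Math. 314 (2017), 540.
\bibitem{BFS} V. Bach, J. Fr\"ohlich and I.~M. Sigal, \emph{Quantum electrodynamics of confined nonrelativistic particles}, Adv. Math. 137 (1998), 299.
\bibitem{BDFH} M. Ballesteros, D.-A. Deckert, J. Faupin and F. H\"anle, \emph{One-boson scattering processes in the massive Spin-Boson model}, arXiv:1810.09135.
\bibitem{BDHres} M. Ballesteros, D.-A. Deckert and F. H\"anle, \emph{Analyticity of resonances and eigenvalues and spectral properties of the massless Spin-Boson model}, arXiv:1801.04021.
\bibitem{BDH} M. Ballesteros, D.-A. Deckert and F. H\"anle, \emph{Relation between the resonance and the scattering matrix in the massless Spin-Boson model}, arXiv:1801.04843.
\bibitem{BDH2} M. Ballesteros, D.-A. Deckert and F. H\"anle, \emph{One-boson scattering processes in the massless Spin-Boson model -- a non-perturbative formula}, arXiv:1907.03013.
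\bibitem{BLZ} V. Bazhanov, S. Lukyanov and A. Zamolodchikov, \emph{Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz}, Commun. Math. Phys. 177 (1996), 381.
\bibitem{BG} A. Burshtein and M. Goldstein, \emph{Inelastic decay from integrability}, arXiv:2308.15542.
\bibitem{DDR} G. Dell'Antonio, S. Doplicher and D. Ruelle, \emph{A theorem on canonical commutation and anticommutation relations}, Commun. Math. Phys. 2 (1966), 223.
\bibitem{DGK} W. De Roeck, M. Griesemer and A. Kupiainen, \emph{Asymptotic completeness for the massless spin-boson model}, Adv. Math. 268 (2015), 62.
\bibitem{EGW} R. Egger, H. Grabert and U. Weiss, \emph{Crossover from coherent to incoherent dynamics in damped quantum systems}, Phys. Rev. E 55 (1997), R3809.
\bibitem{FHV} M. Falconi, B. Hinrichs and J. Valent\'in Mart\'in, \emph{Non-trivial renormalization of spin-boson models with supercritical form factors}, arXiv:2508.00805.
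\bibitem{FLS} P. Fendley, F. Lesage and H. Saleur, \emph{A unified framework for the Kondo problem and for an impurity in a Luttinger liquid}, J. Stat. Phys. 85 (1996), 211.
\bibitem{HLV} B. Hinrichs, J. Lampart and J. Valent\'in Mart\'in, \emph{Ultraviolet renormalization of spin boson models I. Normal and 2-nilpotent interactions}, arXiv:2502.04876.
\bibitem{KKPMS} O. Kashuba, D.~M. Kennes, M. Pletyukhov, V. Meden and H. Schoeller, \emph{The quench dynamics of a dissipative quantum system: a renormalization group study}, arXiv:1307.3191.
\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1976.
\bibitem{Leggett} A.~J. Leggett, S. Chakravarty, A.~T. Dorsey, M.~P.~A. Fisher, A. Garg and W. Zwerger, \emph{Dynamics of the dissipative two-state system}, Rev. Mod. Phys. 59 (1987), 1.
\bibitem{LS} F. Lesage and H. Saleur, \emph{Boundary interaction changing operators and dynamical correlations in quantum impurity problems}, Phys. Rev. Lett. 80 (1998), 4370.
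\bibitem{LSS} F. Lesage, H. Saleur and S. Skorik, \emph{Form factors approach to current correlations in one-dimensional systems with impurities}, Nucl. Phys. B 474 (1996), 602.
\bibitem{Onsager} L. Onsager, \emph{Electrostatic interaction of molecules}, J. Phys. Chem. 43 (1939), 189.
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.
\bibitem{SW} M. Sassetti and U. Weiss, \emph{Correlation functions for dissipative two-state systems: effects of the initial preparation}, Phys. Rev. A 41 (1990), 5383.
\bibitem{Simon} B. Simon, \emph{Resonances in $n$-body quantum systems with dilatation analytic potentials and the foundations of time-dependent perturbation theory}, Ann. of Math. 97 (1973), 247.
\end{thebibliography}

\end{document}
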